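\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\tw}{\mathsf{tw}}
\newcommand{\fvn}{\mathsf{fvn}}
\newcommand{\md}{\mathsf{mod}}
\newcommand{\tp}{\mathsf{top}}
\newcommand{\Imp}{\mathsf{Imp}}
\newcommand{\Extend}{\mathsf{Extend}}
\newcommand{\Reduce}{\mathsf{Reduce}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}

\title{Treewidth Parameterized by Treewidth and by\\ Deletion Distance to Small Treewidth}
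\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that computes an optimal tree decomposition of an $n$-vertex graph of treewidth $k$ in $2^{\OO(k\log k)}\cdot n^{\OO(1)}$ time. The best previous dependence on $k$ was $2^{\OO(k^2)}$, due to Korhonen and Lokshtanov~[STOC~'23].

For every fixed $\eta$, a variant of the algorithm runs in single exponential time in the number of vertex deletions needed to reach treewidth at most $\eta$. The case $\eta=1$ is the theorem of Molter, Zehavi, and Zivan~[ICALP~'25] on the feedback vertex number, and they left the case $\eta=2$ open. Whether $2^{\OO(k)}\cdot n^{\OO(1)}$ time suffices for all graphs remains open.
\end{abstract}

\section{Introduction}

\emph{Treewidth} measures how well a graph can be taken apart along small separators that are arranged in a tree. It is central to the theory of graph minors~\cite{RS86}, and many NP-hard problems can be solved in linear time when a tree decomposition of constant width is available~\cite{Cou90,Cyg15}. The cost of these algorithms grows quickly with the width. This makes the computation of an optimal tree decomposition one of the basic tasks of parameterized complexity.

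Arnborg, Corneil, and Proskurowski~\cite{ACP87} proved that the task is NP-hard and that width $k$ can be tested in $\OO(n^{k+2})$ time. The dynamic programs of Bodlaender and Kloks~\cite{BK96} and of Lagergren and Arnborg~\cite{LA91} led to Bodlaender's $2^{\OO(k^3)}\cdot n$ time algorithm~\cite{Bod96}. That dependence on $k$ stood until Korhonen and Lokshtanov~\cite{KL23} achieved $2^{\OO(k^2)}\cdot n^4$ time. To the best of our knowledge, it has not been improved since. Single exponential time, that is, $2^{\OO(k)}\cdot n^{\OO(1)}$, is known to suffice for a $2$-approximation~\cite{Kor21}.

Exact single exponential algorithms exist for larger parameters. Chapelle et al.~\cite{CLTV17} and Fomin et al.~\cite{FLMT18} gave them for the vertex cover number. Molter, Zehavi, and Zivan~\cite{MZZ25} then obtained $2^{\OO(\fvn(G))}\cdot n^{\OO(1)}$ time, where $\fvn(G)$ is the feedback vertex number. They asked about the deletion distance to other graph classes and named the graphs of treewidth two as a natural next case.

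\subsection{Our Contribution}

We strengthen the theorem of Molter, Zehavi, and Zivan in two directions. First, we replace the feedback vertex number by the treewidth itself, at the price of a logarithmic factor in the exponent.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given an $n$-vertex graph $G$ and an integer $k$, runs in $2^{\OO(k\log k)}\cdot n^{\OO(1)}$ time and either outputs a tree decomposition of $G$ of width at most $k$ or correctly reports that $\tw(G)>k$.
\end{theorem}

Second, we keep the running time single exponential and replace forests by graphs of small treewidth. A set $S$ with $\tw(G-S)\le\eta$ is called a \emph{treewidth-$\eta$ modulator}. We write $\md_\eta(G)$ for the minimum size of such a set.

\begin{theorem}\label{thm:mod}
Given an $n$-vertex graph $G$, an integer $\eta\ge1$, and a treewidth-$\eta$ modulator $S$, an optimal tree decomposition of $G$ can be computed deterministically in time
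\[
2^{\OO(|S|+\eta^2\log^3(|S|+\eta+1))}\cdot n^{\OO(1)}.
\]
For every fixed $\eta$, it can be computed from $G$ alone in $2^{\OO(\md_\eta(G))}\cdot n^{\OO(1)}$ time.
\end{theorem}

Since $\md_1(G)=\fvn(G)$, Theorem~\ref{thm:mod} contains the main theorem of~\cite{MZZ25}, and the case $\eta=2$ answers the question above. The first bound remains single exponential in $|S|$ for $\eta$ as large as $\sqrt{|S|/\log^3|S|}$.

Theorem~\ref{thm:main} does not reach $2^{\OO(k)}$, but its exponent $k^{1+o(1)}$ is conditionally optimal in the following sense. The Exponential Time Hypothesis has recently been refuted, while the weaker Satisfiability Hypothesis of Stearns and Hunt remains plausible~\cite{MIT26}. Under the latter, a reduction of Bonnet~\cite{Bon26a} rules out $2^{\OO(n^{1-\varepsilon})}$ time, and hence $2^{\OO(k^{1-\varepsilon})}\cdot n^{\OO(1)}$ time, for every $\varepsilon>0$~\cite[Table~1]{MIT26}.

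Both theorems come from one dynamic program with three ingredients.
\begin{itemize}
\item We store vertex sets that have a partial tree decomposition. We show that such a set can be discarded whenever a superset is stored, even if the two decompositions are unrelated.
\item We show that in every family of more than $2^{\OO(k\log k)}$ stored sets, some member can be enlarged. The key is an exchange argument that transfers part of the decomposition of one member to another.
\item In the presence of a modulator, we show the same for families of single exponential size.
\end{itemize}

\subsection{Further Related Work}

Our starting point is the reduction of Korhonen and Lokshtanov~\cite{KL23} to their problem \textsc{Subset Treewidth}, which we use as a black box. Growing partial solutions by important separators is also their idea. Lemma~\ref{lem:push} is a version of their pulling lemma, which is related to safe separators~\cite{BKo06}. Their algorithm branches and needs only polynomial space, whereas ours uses exponential space.

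Several other known ideas enter our proofs. Building feasible vertex sets from the bottom up goes back to~\cite{ACP87} and underlies the solver of Tamaki~\cite{Tam19}. The uncrossing in Lemma~\ref{lem:combine} is in the spirit of proofs of the treewidth duality theorem~\cite{BD02,ST93}. Section~\ref{sec:reduce} uses chains of minimum cuts and a recursion that either raises the flow or splits the instance, as do treewidth reduction~\cite{MOR13} and flow augmentation~\cite{KKPW24}. Doing work at the moment of smallest load is the principle behind typical sequences~\cite{BK96,LA91}. Lemma~\ref{lem:last} resembles Tamaki's commitment rule for directed pathwidth~\cite{Tam11}.

In polynomial time, treewidth cannot be approximated within any constant factor unless $\mathrm{P}=\mathrm{NP}$~\cite{Bon26b}.

\section{Algorithm Overview}\label{sec:overview}

This section describes the algorithm informally. None of the proofs depends on it.

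\subsection{From Tree Decompositions to Vertex Sets}

By~\cite{KL23}, it suffices to decompose $G$ around a set $W$ of $\OO(k)$ vertices, where parts of the graph that avoid $W$ may be left undecomposed. We call a vertex set \emph{solved} if it can be decomposed in this weak sense. A solved set with at most $k+1$ neighbors arises from at most two smaller ones. If we only know solved supersets of the smaller sets, then we can still find a solved superset of the larger one by enumerating important separators. Hence $n$ rounds decide whether the whole vertex set is solved. The difficulty is to keep the table small between rounds.

\subsection{Keeping the Table Small}

We try to identify each stored set by $\OO(k)$ answers with $k^{\OO(1)}$ options each. We lay a chain of disjoint minimum cuts through the part of the graph where the set is still unknown, and we ask where its neighborhood lies on this chain. Every answer splits the unknown part or increases the flow through it.

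This can only fail if the stored sets end at many well-separated places of the chain. In that case their decompositions move along the chain while keeping some other vertices in their bags. We call the number of these vertices the \emph{load}. Two of the sets carry the same load on the same stretch of the chain. The one that ends earlier can then copy the moves of the other and advance further.

\subsection{Using a Modulator}

If we add a modulator to $W$, then $G-W$ has small balanced separators. With their help, a set that has $\OO(\eta\log k)$ unused places in its bag can be enlarged to the side of an important separator, and there are only single exponentially many of those. Every other set is reached from such sets by $\OO(\eta\log k)$ increases of the neighborhood size. Each increase has few options, by a relative version of the argument above.

\subsection{Organization of the Paper}

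Section~\ref{sec:prelims} lists notation and known results. Section~\ref{sec:concepts} introduces solved sets and ways to modify them. Section~\ref{sec:dp} presents the dynamic program, and Sections~\ref{sec:reduce} and~\ref{sec:modulator} give the two subroutines that shrink its table. Section~\ref{sec:correct} proves the theorems, and Section~\ref{sec:conclusion} lists open questions.

\section{Preliminaries}\label{sec:prelims}

Let $G=(V,E)$ be a graph with $n$ vertices. For $U\subseteq V$, let $N(U)$ be the set of vertices outside $U$ with a neighbor in $U$, let $N[U]=U\cup N(U)$, and let $d(U)=|N(U)|$. A subscript indicates a graph other than $G$. The \emph{components} of $U$ are the vertex sets of the connected components of $G[U]$. Every component $C$ of $U$ satisfies $N(C)\subseteq N(U)$. The set $U$ is \emph{$Z$-rooted} if $Z\subseteq U$ and every component of $U$ meets $Z$. A family of sets \emph{covers} $U$ if one of its members contains $U$. It covers another family if it covers every member of that family.

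For all $A,B\subseteq V$ we have
\begin{align}
d(A\cap B)+d(A\cup B)&\le d(A)+d(B),\label{eq:sub}\\
d(A\setminus N[B])+d(B\setminus N[A])&\le d(A)+d(B).\label{eq:posi}
\end{align}
The first inequality is the usual submodularity. The second follows from $N(A\setminus N[B])\subseteq (N(A)\setminus B)\cup(N(B)\cap A)$ and the symmetric inclusion.

For $Y\subseteq A$, a \emph{$(Y,A)$-minimizer} is a set $R$ with $Y\subseteq R\subseteq A$ for which $d(R)$ is minimum. By~\eqref{eq:sub}, there is a largest minimizer, which contains all others. It can be found in polynomial time by a maximum flow computation. Deleting components that avoid $Y$ from a minimizer leaves a minimizer.

\begin{lemma}[Important Separators~\cite{CLL09,Marx06}]\label{lem:imp}
Given a graph $H$, sets $\emptyset\ne Z\subseteq A\subseteq V(H)$, and an integer $r\ge0$, we can compute in $4^r\cdot|V(H)|^{\OO(1)}$ time a family $\Imp_H(Z,A,r)$ of at most $4^r$ sets with the following properties. Every member $R$ is a $Z$-rooted subset of $A$ with $d_H(R)\le r$. For every $Z$-rooted $Y\subseteq A$ with $d_H(Y)\le r$, some member is a $(Y,A)$-minimizer in $H$.
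\end{lemma}

To obtain this form from the usual one, add a vertex $t$ adjacent to $V(H)\setminus A$. For every important $Z$--$t$ separator of size at most $r$, with $Z$ and $t$ undeletable, list the set of vertices that remain reachable from $Z$. A $Z$-rooted $(Y,A)$-minimizer is contained in a listed set with at most as many neighbors, and that set is again a minimizer.

\begin{definition}[Tree Decomposition and Torso]
A \emph{tree decomposition} of $G$ is a tree with a \emph{bag} $X_t\subseteq V$ at each node $t$, such that every edge lies in some bag and the nodes whose bags contain any given vertex form a non-empty subtree. Its \emph{width} is the largest bag size minus one, and $\tw(G)$ is the smallest possible width. The \emph{torso} of $X\subseteq V$ is the graph on $X$ in which two vertices are adjacent if $G$ has a path between them with no internal vertex in $X$.
\end{definition}

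\begin{theorem}[\cite{Kor21}]\label{thm:apx}
In $2^{\OO(k)}\cdot n^{\OO(1)}$ time we can compute a tree decomposition of width at most $2k+1$ or conclude that $\tw(G)>k$.
\end{theorem}

\begin{theorem}[{\cite[Section~2.1]{KL23}}]\label{thm:kl}
Let $W_0$ be a largest bag of a given tree decomposition of $G$. Suppose that we are also given a set $X\supseteq W_0$ and a tree decomposition of its torso of width at most $|W_0|-2$. Then we can compute in polynomial time a tree decomposition of $G$ of width at most $|W_0|-1$ with strictly fewer bags of size $|W_0|$.
\end{theorem}

\begin{theorem}[\cite{FLMS12,KLP16}]\label{thm:findmod}
For every fixed $\eta$, a minimum treewidth-$\eta$ modulator can be computed in $2^{\OO(\md_\eta(G))}\cdot n^{\OO(1)}$ time.
\end{theorem}

\section{Main Concepts for the Algorithm}\label{sec:concepts}

In Sections~\ref{sec:concepts} to~\ref{sec:modulator} we fix a connected graph $G=(V,E)$, an integer $k$ with $1\le k\le n$, and a non-empty set $W\subseteq V$. A vertex set is \emph{free} if it avoids $W$. It is \emph{rooted} if each of its components meets $W$.

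\subsection{Solved Sets and Pieces}

We describe partial tree decompositions by elimination orderings.

\begin{definition}[Piece and Solved Set]
Given an ordering of $U\subseteq V$, a \emph{piece} is a component of a prefix of the ordering that contains a vertex of $W$. The ordering is \emph{valid} if every piece $P$ satisfies $d(P)\le k$. The set $U$ is \emph{solved} if it has a valid ordering.
\end{definition}

Whenever an algorithm receives or computes a solved set, the set comes with a valid ordering, and its pieces refer to that ordering. Free sets are solved, and so are prefixes of valid orderings. A set is solved if and only if all of its components are solved.

Let $\tp(P)$ be the last vertex of a piece $P$. Then $P$ is a component of the prefix that ends in $\tp(P)$, so distinct pieces have distinct top vertices. The components of $P\setminus\{\tp(P)\}$ that meet $W$ are pieces, and we call them the \emph{children} of $P$. Every piece $P$ that is not a component of $U$ is a child of exactly one piece $P'$, its \emph{parent}, whose top vertex is the first vertex of $N(P)\cap U$. We have
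\begin{equation}\label{eq:parent}
N(P)\subseteq N(P')\cup\{\tp(P')\}.
\end{equation}

\begin{lemma}\label{lem:torso}
If $\tw(G)\le k$, then $V$ is solved. Given a valid ordering of $V$, we can compute in polynomial time a set $X\supseteq W$ and a tree decomposition of its torso of width at most $k$.
\end{lemma}
\begin{proof}
Root a tree decomposition of width at most $k$. Order the vertices by non-increasing depth of the highest node whose bag contains them. Let $P$ be a piece and let $t$ be the highest node whose bag meets $P$. A vertex $v\in N(P)$ occurs in a bag at or below $t$, and it comes after all of $P$ in the ordering. Hence $v\in X_t$. Since $X_t$ also meets $P$, we get $d(P)\le k$.

For the second statement, let $X$ be the set of top vertices of pieces. Every $w\in W$ is the top vertex of its component in the prefix that ends in $w$, so $W\subseteq X$. The pieces form a tree with root $V$. Give $P$ the bag $N(P)\cup\{\tp(P)\}$. By~\eqref{eq:parent}, a vertex $v\in N(P)$ stays in the bags on the path towards the root until it is the top vertex. So all bags are subsets of $X$, and the bags containing $v$ form a subtree. Consider a path between $u,v\in X$ with no internal vertex in $X$, where $u$ comes before $v$. Let $P$ be the piece with top vertex $u$. The first vertex of the path outside $P$ lies in $N(P)\subseteq X$, so it is $v$. Thus the bag of $P$ contains $u$ and $v$.
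\end{proof}

A subset of a solved set need not be solved. The next lemma gives two cases in which it is.

\begin{lemma}\label{lem:restrict}
Let $R$ be a $(Y,A)$-minimizer.
\begin{enumerate}
\item If $A$ is solved, then $R$ is solved.
\item If $B$ is solved and disjoint from $N[Y]$, then $B\setminus N[R]$ is solved.
\end{enumerate}
In both cases the restriction of the given ordering is valid.
\end{lemma}
\begin{proof}
If we restrict an ordering to the vertices in a set $D$, then every new piece is a component of $P\cap D$ for an old piece $P$. So it suffices to show $d(P\cap D)\le d(P)$. For a piece $P$ of $A$ we have $d(P\cup R)\ge d(R)$, and~\eqref{eq:sub} gives $d(P\cap R)\le d(P)$. For a piece $P$ of $B$ we have $Y\subseteq R\setminus N[P]$. Hence $d(R\setminus N[P])\ge d(R)$, and~\eqref{eq:posi} gives $d(P\setminus N[R])\le d(P)$.
\end{proof}

\subsection{Modifications for Solved Sets}

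We grow solved sets by moves in which the old and the new neighborhood fit into one bag.

\begin{definition}[Narrow Pair, Step, and Sweep]
A pair $(Y,Y')$ with $Y\subseteq Y'$ is \emph{narrow} if $|N(Y)\cup N(Y')|\le k+1$. Its \emph{side} is $Y'\setminus N[Y]$. A \emph{step} is a narrow pair whose side is solved. A \emph{sweep} from $Y_0$ to $Y_z$ is a sequence $Y_0,\dots,Y_z$, with $z\ge0$, in which all consecutive pairs are steps.
\end{definition}

\begin{observation}\label{obs:dominate}
If $(Y,Y')$ is narrow, $Y\subseteq R$, and $d(R)\le d(Y)$, then $(R,R\cup Y')$ is narrow and has side $Y'\setminus N[R]$.
\end{observation}
\begin{proof}
Since $N(Y)\subseteq N[R]$, we have $N(R\cup Y')\setminus N(R)\subseteq N(Y')\setminus N(Y)$. The latter set has at most $k+1-d(Y)$ vertices.
\end{proof}

The following lemma is the reason why it is enough to store supersets.

\begin{lemma}[Combining]\label{lem:combine}
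Let $(Y,Y')$ be narrow. Given solved sets $A_1\supseteq Y$ and $A_2\supseteq Y'\setminus N[Y]$, we can compute in polynomial time a solved set $A$ with $Y'\subseteq A\subseteq A_1\cup A_2\cup Y'$. In particular, if $Y$ is solved and $(Y,Y')$ is a step, then $Y'$ is solved.
\end{lemma}
\begin{proof}
We maintain pairwise disjoint sets $Y_1,Y_2,X$ such that, for $i\in\{1,2\}$,
\[
Y_i\subseteq A_i,\qquad N(Y_i)\subseteq X,\qquad |X|\le k+1,\qquad N[Y']\subseteq Y_1\cup Y_2\cup X.
\]
Initially $Y_1=Y$, $Y_2=Y'\setminus N[Y]$, and $X=N(Y)\cup N(Y')$. Suppose that for some $i$, a $(Y_i,A_i)$-minimizer $R$ has $d(R)<d(Y_i)$. Then we replace $Y_i$ by $R$, the set $Y_{3-i}$ by $Y_{3-i}\setminus N[R]$, and $X$ by $N(R)\cup(X\setminus N[R])$. The new sets are disjoint and their union contains the old union. A neighbor of $Y_{3-i}\setminus N[R]$ is not in $R$, so it lies in $N(R)$ or in $X\setminus N[R]$. Finally, $|X|$ decreases because $N(Y_i)\subseteq X\cap N[R]$.

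After at most $k+1$ replacements, each $Y_i$ is a $(Y_i,A_i)$-minimizer and hence solved by Lemma~\ref{lem:restrict}. There is no edge between $Y_1$ and $Y_2$, so $Y_1\cup Y_2$ is solved. Append the vertices of $X\cap Y'$ to its ordering, and let $A$ be the resulting set. Every new prefix has all its neighbors in $X$ and contains a vertex of $X$, so it has at most $k$ neighbors. For the last statement, take $A_1=Y$ and $A_2=Y'\setminus N[Y]$.
\end{proof}

Next, we show that enlarging the first set of a sweep enlarges the whole sweep.

\begin{lemma}[Pushing]\label{lem:push}
Let $Y=Y_0,\dots,Y_z=U$ be a sweep, let $A\supseteq Y$ be solved, and let $R$ be a $(Y,A)$-minimizer. Then $R\cup Y_0,\dots,R\cup Y_z$ is a sweep, $R\cup U$ is solved, and $d(R\cup U)\le d(U)$. All orderings involved can be computed in polynomial time.
\end{lemma}
\begin{proof}
We have $d(R\cap Y_t)\ge d(R)$, so~\eqref{eq:sub} gives $d(R\cup Y_t)\le d(Y_t)$. By Observation~\ref{obs:dominate}, the pair $(R\cup Y_t,R\cup Y_{t+1})$ is narrow and has side $(Y_{t+1}\setminus N[Y_t])\setminus N[R]$. This side and the set $R$ are solved by Lemma~\ref{lem:restrict}. Now apply Lemma~\ref{lem:combine} to each step.
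\end{proof}

\subsection{Candidates and Their Parts}

The table of the dynamic program consists of the following sets. The parameter $F$ is empty everywhere except in one application in Section~\ref{sec:modulator}.

\begin{definition}[Candidate and Colors]
Let $F\subseteq V$ with $|F|\le k+1$. An \emph{$F$-candidate} is a non-empty, solved, and rooted set $U\subseteq V\setminus F$ with $|N(U)\cup F|\le k+1$. It gives every vertex one of three \emph{colors}: the vertices of $U$ are \emph{inner}, those of $N(U)\cup F$ are \emph{border}, and all others are \emph{outer}. A \emph{candidate} is an $\emptyset$-candidate.
\end{definition}

No edge joins an inner and an outer vertex. The colors on $W$ correspond to the traces used in~\cite{CLTV17,MZZ25}.

Every piece of an $F$-candidate $U$ has a sweep to $U$. Indeed, by~\eqref{eq:parent} a piece and its parent form a step, whose side consists of components of a prefix. One more step leads from a component of $U$ to $U$.

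\begin{definition}[Parts]
A candidate $U$ with $|U\cap W|=1$ has no \emph{parts}. If $U$ is disconnected, then its two parts are one component and the union of the other components. If $U$ is connected and $|U\cap W|\ge2$, then its only part is the union of the children of the piece $U$.
\end{definition}

Every part $Y$ of $U$ is a smaller candidate, and $(Y,U)$ is a step. The side of this step is the other part if $U$ is disconnected. If $U$ is connected, then the side is free, because $\tp(U)\in N(Y)$.

\begin{observation}\label{obs:trim}
Let $A$ be solved and let $Y\subseteq A$ meet $W$ and satisfy $d(Y)\le k+1$. Deleting the free components of a $(Y,A)$-minimizer yields a candidate that contains every rooted subset of $Y$.
\end{observation}

This follows from Lemma~\ref{lem:restrict}. We say that the candidate is obtained by \emph{trimming $A$ around $Y$}.

\section{The Dynamic Programming Algorithm}\label{sec:dp}

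Each round of the dynamic program first extends the table and then shrinks it. The extension works as follows.

\begin{mdframed}[nobreak=true]
\textbf{Algorithm 1} ($\Extend$)\textbf{.}\\
\textbf{Input:} A family $\cF$ of candidates.\\
\textbf{Output:} A family of candidates.
\smallskip\hrule
\begin{enumerate}
\item For every $w\in W$, output all members of $\Imp_G(\{w\},(V\setminus W)\cup\{w\},k)$.
\item Go through all choices of
\begin{itemize}
\item $A_1\in\cF$ and $A_2\in\cF\cup\{V\setminus W\}$,
\item $\emptyset\ne Z_1\subseteq W\cap A_1$ and $R\in\Imp_G(Z_1,A_1,k+1)$,
\item $Q\subseteq N(R)$ and $Z_2\subseteq W\cap(N[R]\cup A_2)$, and
\item $R'\in\Imp_{G-Q}\bigl((N[R]\cup Z_2)\setminus Q,\ (N[R]\cup A_2)\setminus Q,\ k+1-d(R)\bigr)$.
\end{itemize}
For each choice, apply Lemma~\ref{lem:combine} to $(R,R')$, $A_1$, and $A_2$. Trim the result around $R'$ and output it.
\end{enumerate}
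\end{mdframed}

\begin{lemma}\label{lem:extend}
$\Extend(\cF)$ consists of at most $2^{\OO(k+|W|)}(|\cF|+1)^2$ candidates and is computed in this time up to a factor $n^{\OO(1)}$. It covers every candidate all of whose parts are covered by $\cF$.
\end{lemma}
\begin{proof}
The bounds follow from Lemma~\ref{lem:imp}. The sets of Step~1 are candidates, since every ordering that ends in $w$ is valid. They cover all candidates without parts. In Step~2 we have $R\subseteq R'$ and $N(R')\subseteq Q\cup N_{G-Q}(R')$. So $(R,R')$ is narrow, its side lies in $A_2$, and the output is a candidate.

Let $U$ be a candidate with a part $Y$, and let $A_1\in\cF$ contain $Y$. Let $A_2\in\cF$ contain the other part if there is one, and let $A_2=V\setminus W$ otherwise. For $Z_1=Y\cap W$, some choice of $R$ has $Y\subseteq R$ and $d(R)\le d(Y)$. By Observation~\ref{obs:dominate}, the pair $(R,R\cup U)$ is narrow and its side lies in $A_2$.

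Choose $Q=N(R)\setminus U$ and $Z_2=U\cap W$. Then $R\cup U$ is $((N[R]\cup Z_2)\setminus Q)$-rooted and lies in $(N[R]\cup A_2)\setminus Q$. Its neighborhood in $G-Q$ is $N(R\cup U)\setminus N(R)$, which has size at most $k+1-d(R)$. Hence some choice of $R'$ contains $U$, and so does the corresponding output.
\end{proof}

\begin{definition}[Dynamic Programming Table]
Let $\Reduce$ be a procedure that maps each family of candidates to a family of candidates that covers it. We set $\cF_0=\emptyset$ and $\cF_{i+1}=\Reduce(\Extend(\cF_i))$.
\end{definition}

The next two propositions provide our two implementations of $\Reduce$. We prove them in Sections~\ref{sec:reduce} and~\ref{sec:modulator}, respectively.

\begin{proposition}\label{prop:reduce}
Let $r=k+1-|F|\ge0$, and let $\cG$ be a family of $F$-candidates that all color $W$ in the same way. In $(|\cG|+n)^{\OO(1)}$ time we can compute a family of at most $(k+2)^{\OO(r)}$ $F$-candidates that covers $\cG$.
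\end{proposition}

\begin{proposition}\label{prop:reducemod}
Suppose that we are given a tree decomposition of $G-W$ of width at most $\eta$, and let $s=(\eta+1)(12+\lceil\log_{4/3}(k+1)\rceil)$. There is a number
\[
\Gamma=2^{\OO(k+|W|)}\cdot(k+|W|)^{\OO(s^2)}
\]
such that for every family $\cG$ of candidates, we can compute a family of at most $\Gamma$ candidates that covers $\cG$ in $(\Gamma+|\cG|+n)^{\OO(1)}$ time.
\end{proposition}

\section{Computing a Small Covering Family}\label{sec:reduce}

In this section we prove Proposition~\ref{prop:reduce}. Here, an \emph{improvement} of $U\in\cG$ is an $F$-candidate that properly contains $U$ and colors $W$ in the same way. We repeatedly replace a member by an improvement and remove duplicates. This can happen at most $n|\cG|$ times, and the family always covers the original one. It therefore suffices to find an improvement in polynomial time whenever the family is too large.

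\subsection{Cells and Chains of Cuts}

A member $U$ is \emph{tight} if every $v\in N(U)\setminus(W\cup F)$ is joined to $W$ by a path whose other vertices are all outer. Suppose that this fails for $v$. Let $U^+$ consist of $U$, the vertex $v$, and those components of the set of outer vertices that are adjacent to $v$. These components are free, and $N(U^+)\subseteq N(U)\cup F$. So $(U,U^+)$ is a step and $U^+$ is an improvement. From now on we assume that all members of $\cG$ are tight.

\begin{definition}[Cell]
A \emph{cell} is a pair $(C,\cH)$ with $C\subseteq V\setminus(W\cup F)$ and $\emptyset\ne\cH\subseteq\cG$, such that all $U\in\cH$ color $N(C)$ in the same way and have the same number $c=|N(U)\cap C|$. We call $c$ the \emph{weight} of the cell and the sets $N(U)\cap C$ its \emph{patterns}.
\end{definition}

Fix a cell. Let $Z$, $Q$, and $T$ be the sets of inner, border, and outer vertices of $N(C)$, respectively. Note that $|Q|\le k+1$. Let $H=G[Z\cup C\cup T]$. A \emph{cut} is a set $M$ with $Z\subseteq M$ and $N_H[M]\subseteq Z\cup C$. The \emph{flow} $\lambda$ of the cell is the minimum of $d_H(M)$ over all cuts. For $U\in\cH$ the set $U\cap V(H)$ is a cut, so $\lambda\le c$. By Menger's theorem there are $\lambda$ paths from $Z$ to $T$ whose interiors are disjoint subsets of $C$. We call them the \emph{flow paths}.

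The set $C$ avoids $W$, and every $U\in\cH$ is rooted and tight. This has the following consequences in $H$.
\begin{itemize}
\item[(P1)] Every inner vertex is joined to $Z$ by a path of inner vertices.
\item[(P2)] Every border vertex has an inner neighbor, and it is joined to $T$ by a path whose other vertices are outer.
\end{itemize}
Assume that $c\ge1$. Then (P1) and (P2) give $\lambda\ge1$.

We now construct the \emph{chain} of the cell. Let $M_0=\emptyset$ and $L_0=Z$. As long as some cut $M\supseteq M_i\cup L_i$ has $d_H(M)=\lambda$, let $M_{i+1}$ be an inclusion-minimal such cut and let $L_{i+1}=N_H(M_{i+1})$. Let $M_m$ be the last cut constructed, so $m\ge1$. Finally, set $M_{m+1}=Z\cup C$ and $L_{m+1}=T$. The chain can be computed in polynomial time. We call a set inner or outer if all its vertices have that color.

\begin{observation}\label{obs:chain}
The chain has the following properties.
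\begin{enumerate}
\item Every flow path meets every $L_i$ exactly once, and its vertices in $M_i$ are exactly those before this vertex. For $1\le i\le m$, every vertex of $L_i$ lies on a flow path.
\item For $0\le a<b\le m$, every component of $M_b\setminus M_a$ meets $L_a$.
\item Let $U\in\cH$. If $L_a$ is inner, then $M_a$ is inner. If $L_b$ is outer, then $V(H)\setminus M_b$ is outer.
\end{enumerate}
\end{observation}
\begin{proof}
For $1\le i\le m$, a path in $H$ can leave $M_i$ only through $L_i$, and $|L_i|=\lambda$. This gives the first statement. A component of $M_{a+1}\setminus M_a$ that avoids $L_a$ is a component of $M_{a+1}$, and deleting it would contradict minimality. Moreover, every vertex of $L_i$ with $1\le i\le m$ has a neighbor in $M_i\setminus M_{i-1}$. The second statement follows by induction on $b$.

If $L_a$ is inner, then $M_a$ has no border vertex by (P2). All components of $M_a$ meet $Z$, so $M_a$ is inner. If $L_b$ is outer, then $V(H)\setminus M_b$ has no inner vertex by (P1). A border vertex in this set would have an inner neighbor in $M_b$ and thus lie in $L_b$, which is impossible.
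\end{proof}

An interval $[a,b]$ with $1\le a<b\le m$ is \emph{busy} if $M_b\setminus M_a$ is connected and there is a $U\in\cH$ for which $L_a$ is inner and $L_b$ is outer.

\subsection{Exchanging Sweeps Between Two Candidates}

We now come to the main argument. Let
\[
g=2k+1,\qquad \Lambda=(k+1)g+(k+1)^2+1,\qquad \beta=((k+1)^2+1)\Lambda.
\]

\begin{lemma}\label{lem:exchange}
Given $\beta$ pairwise disjoint busy intervals, we can compute an improvement of a member of $\cH$ in polynomial time.
\end{lemma}
\begin{proof}
Let the intervals be $[a_1,b_1],\dots,[a_\beta,b_\beta]$ from left to right, and let $U_j\in\cH$ witness that the $j$th one is busy. Put $a_{\beta+1}=b_\beta$ and define
\[
D_j=C\setminus M_{a_j},\qquad \hat L_j=L_{a_j},\qquad K_j=D_j\setminus D_{j+1},\qquad K_{i,j}=K_i\cup\dots\cup K_j.
\]
We call $K_1,\dots,K_\beta$ the \emph{layers}. They are free and have no neighbors in $T$. We use the following properties.
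\begin{itemize}
\item[(L1)] Every edge between $D_j$ and $(Z\cup C)\setminus D_j$ has one end in $\hat L_j$. If $j\ge2$, its other end is in $K_{j-1}$.
\item[(L2)] Every $K_{i,j}$ is connected, and $\hat L_j\subseteq K_j$.
\item[(L3)] The set $U_j$ contains $K_1,\dots,K_{j-1}$ and $\hat L_j$. It avoids $D_{j+1}$ and does not contain all of $K_j$.
\item[(L4)] If a piece $P$ of a member of $\cH$ meets $D_i$, where $i\le\beta$, then $P$ meets each of $K_1,\dots,K_i$ and contains all but at most $k$ of them.
\end{itemize}
Property (L1) holds by the construction of the chain. For (L2), every component of $K_j$ meets $\hat L_j$ by Observation~\ref{obs:chain}, and $\hat L_j$ lies in the connected subset $M_{b_j}\setminus M_{a_j}$ of $K_j$. A flow path joins consecutive layers. Property (L3) follows from Observation~\ref{obs:chain}, since $K_j$ has a neighbor in the outer set $D_{j+1}$. For (L4), the piece $P$ is connected and meets $W$, so it contains a path in $H$ from $D_i$ to $Z$. This path meets $\hat L_1,\dots,\hat L_i$. Every layer that $P$ meets but does not contain includes a vertex of $N(P)$, and $d(P)\le k$.

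\medskip\noindent\textbf{Choosing a stretch.}
For every $v\in Q$, mark the first $k+1$ layers that contain a neighbor of $v$, or all such layers if there are fewer. At most $(k+1)^2$ layers are marked. Hence there is a set $J$ of $\Lambda$ consecutive indices of unmarked layers. Let $Q'$ be the set of vertices of $Q$ with a neighbor in one of these layers. Each of them has neighbors in $k+1$ layers before $J$. So (L4) gives the following.
\begin{itemize}
\item[(L5)] If a piece $P$ of a member of $\cH$ meets $D_i$ for some $i\in J$, then $Q'\subseteq N(P)$.
\end{itemize}

\begin{claim}\label{claim:advance}
Let $i\le j$ be in $J$, and let $P$ be a piece of $U_j$ that contains $K_i$.
\begin{enumerate}
\item Every set $R\supseteq P$ satisfies $d(R\cup K_{i,j})\le d(R)$.
\item Given a solved set $A$ with $P\cup K_{i,j}\subseteq A\subseteq P\cup K_{1,\beta}$, we can compute an improvement of $U_j$.
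\end{enumerate}
\end{claim}
\begin{proof}[Proof of the claim]
By (L1) we have $N(K_{i,j})\subseteq N(K_i)\cup Q'\cup\hat L_{j+1}$, and by (L5) the first two sets lie in $N[R]$. So every neighbor $v$ of $R\cup K_{i,j}$ that is not a neighbor of $R$ lies in $\hat L_{j+1}$. The flow path through $v$ runs inside $K_{i,j}$ from $\hat L_i\subseteq R$ until it reaches $v$. Hence it contains a vertex of $N(R)\cap K_{i,j}$, which is not in $N(R\cup K_{i,j})$. The flow paths are disjoint in $C$, and the first statement follows.

By the first statement, the largest $(P,A)$-minimizer $R$ contains $K_{i,j}$. Apply Lemma~\ref{lem:push} to a sweep from $P$ to $U_j$, and let $U^+$ be $U_j\cup R$ without its free components. Then $U^+$ is solved and rooted, and $d(U^+)\le d(U_j)$. It contains $U_j\cup K_{i,j}$, so it properly contains $U_j$. The added vertices lie in layers, and their neighbors outside $C$ lie in $Z\cup Q$. Hence $U^+$ avoids $F$ and colors $W$ as $U_j$ does. Finally, $N(U_j)\cap F\subseteq N(U^+)$ implies $|N(U^+)\cup F|\le|N(U_j)\cup F|$.
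\end{proof}

\noindent\textbf{Finding two members with the same load.}
For $i\le j$, define the \emph{load}
\[
\ell_i(U_j)=\min\{|N(P)\setminus D_i| : P\text{ is a piece of }U_j\text{ that meets }D_i\}.
\]
Such a piece exists by (L3). The load lies in $\{0,\dots,k\}$ and is non-decreasing in $i$. Let $x_h=\min J+hg$ for $0\le h\le k+1$. There are $(k+1)^2+1$ indices $j\in J$ with $j\ge x_{k+1}$. For each of them there is an $h\in\{0,\dots,k\}$ with $\ell_{x_h}(U_j)=\ell_{x_{h+1}}(U_j)$. Two indices $j<j'$ have the same $h$ and the same value $\ell$. With $x=x_h$ and $y=x+2k+1\le j$, we obtain
\[
\ell_x(U_j)=\ell_y(U_j)=\ell_x(U_{j'})=\ell.
\]
Let $P$ be a piece of $U_j$ that attains $\ell_y(U_j)$. Then $|N(P)\setminus D_x|\ge\ell=|N(P)\setminus D_y|$, so $N(P)$ avoids $D_x\setminus D_y$. Since $P$ meets $K_{y-1}$ by (L4), it contains $K_{y-1}$.

Let $P_0$ be an inclusion-minimal piece of $U_{j'}$ that meets $D_{x+k}$. We distinguish two cases.

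\medskip\noindent\textbf{Case 1: $P_0$ meets $D_y$.}
We improve $U_{j'}$. By (L4), $P_0$ contains a layer $K_i$ with $x+k+1\le i\le y$. The set $A=P_0\cup K_{i,j'}$ is connected, and $d(A)\le k$ by Claim~\ref{claim:advance}. By minimality, the children of $P_0$ avoid $D_{x+k}$. They also avoid $Q$, and $N[K_{i,j'}]\subseteq D_{x+k}\cup Q$ by (L1). Hence they are components of $A\setminus\{\tp(P_0)\}$, and all other components of this set are free. So this set is solved, and appending $\tp(P_0)$ gives a valid ordering of $A$. Claim~\ref{claim:advance} now yields an improvement.

\medskip\noindent\textbf{Case 2: $P_0$ avoids $D_y$.}
We improve $U_j$. Let $P_0,P_1,\dots,P_z$ be the pieces of $U_{j'}$ obtained by repeatedly taking the parent, where $P_z$ is a component of $U_{j'}$. By (L4), $P_0$ contains a layer $K_{x'}$ with $x\le x'\le x+k$. We keep $P$ outside $D_y$ and follow the pieces of $U_{j'}$ inside $D_y$, that is, we set
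\[
Y_t=(P\setminus D_y)\cup(P_t\cap D_y)\qquad\text{for }0\le t\le z.
\]
We first show that
\begin{equation}\label{eq:glue}
N(Y_t)\subseteq (N(P)\setminus D_y)\ \cup\ (N(P_t)\cap D_y)\ \cup\ (\hat L_y\setminus N[P_t]).
\end{equation}
Let $v\in N(Y_t)$. Suppose that $v\notin D_y$, so $v\notin P$. If $v$ has a neighbor in $P$, then $v\in N(P)$. Otherwise it has a neighbor in $P_t\cap D_y\subseteq K_{y,j'}$, so $v\in K_{y-1}\cup Q'$ by (L1). As $K_{y-1}\subseteq P$, we get $v\in Q'\subseteq N(P)$. Now suppose that $v\in D_y$, so $v\notin P_t$. If $v\notin N(P_t)$, then $v$ has a neighbor in $P\setminus D_y$. That neighbor is inner for $U_j$ and thus lies in $Z\cup C$. So $v\in\hat L_y$ by (L1). This proves~\eqref{eq:glue}.

Next, we show that $(Y_t,Y_{t+1})$ is narrow. Let $B=N(P_t)\cup N(P_{t+1})$. We have $|B|\le k+1$ by~\eqref{eq:parent}, and $|B\setminus D_x|\ge\ell_x(U_{j'})=\ell$. Consider $v\in\hat L_y\setminus N[P_t]$. The flow path through $v$ visits $K_{x'}\subseteq P_t$ before $v$, so it contains a vertex of $N(P_t)$ in $D_x\setminus D_y$. Therefore $|\hat L_y\setminus N[P_t]|\le|B\cap(D_x\setminus D_y)|$. Applying~\eqref{eq:glue} to $t$ and $t+1$, and using $N[P_t]\subseteq N[P_{t+1}]$, we get
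\[
|N(Y_t)\cup N(Y_{t+1})|\le\ell+|B\cap D_y|+|B\cap(D_x\setminus D_y)|\le|B|\le k+1.
\]

The side of $(Y_t,Y_{t+1})$ lies in $C$, so it is free, and $Y_0$ is contained in the solved set $P$. Apply Lemma~\ref{lem:combine} to each of these pairs in turn, with the side as $A_2$. This gives a solved set $A$ with $Y_z\subseteq A\subseteq P\cup Y_z\subseteq P\cup K_{1,\beta}$. The connected set $K_{x,j}$ lies in $U_{j'}$ and meets $P_0$, so it lies in $P_z$. Moreover, $P\cap D_y\subseteq K_{y,j}$ by (L3). Hence $P\cup K_{y-1,j}\subseteq Y_z$, and Claim~\ref{claim:advance} yields an improvement of $U_j$.
\end{proof}

\subsection{Counting the Patterns}

The \emph{potential} of a cell with weight $c$ and flow $\lambda$ is $\phi=3c-\lambda-1$ if $c\ge1$, and $\phi=0$ if $c=0$. Let $p=8\beta(k+2)^2$.

\begin{lemma}\label{lem:count}
Given a cell, we can in $(|\cH|+n)^{\OO(1)}$ time either compute an improvement of a member of $\cH$ or conclude that the cell has at most $c!\,p^{\phi}$ patterns.
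\end{lemma}
\begin{proof}
We use induction on $\phi$. If $c=0$, then there is one pattern. Otherwise we compute the chain and its busy intervals. The greedy algorithm for intervals finds either $\beta$ disjoint busy intervals or a set $I_0\subseteq\{1,\dots,m\}$ of fewer than $\beta$ indices that meets all busy intervals. In the former case we apply Lemma~\ref{lem:exchange}. In the latter case let
\[
I=\{0,1,m,m+1\}\cup\{i-1,i,i+1 : i\in I_0\},\qquad\text{so that }|I|\le4\beta.
\]
Let $U\in\cH$. Recall that $L_0$ is inner and $L_{m+1}$ is outer. So either some $L_i$ with $i\in I$ is neither inner nor outer, or there are consecutive elements $a<b$ of $I$ such that $L_a$ is inner and $L_b$ is outer. We fix one such choice for $U$ and assign a \emph{type} to $U$ as described below. In each case we form one or two smaller cells whose potentials sum to at most $\phi-1$, and we recurse on them. If a recursive call finds an improvement, then we are done. Otherwise we show that every type accounts for at most $c!\,p^{\phi-1}$ patterns.

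\medskip\noindent\textbf{Case 1: $L_i$ is neither inner nor outer.}
Let $C_1=C\cap M_i$ and $C_2=C\setminus(M_i\cup L_i)$. Let $c_0$, $c_1$, and $c_2$ be the numbers of border vertices in $L_i$, $C_1$, and $C_2$, respectively. The type of $U$ is $(i,c_1,c_2)$. The members of this type with a fixed coloring of $L_i$ form a cell with $C_1$ and a cell with $C_2$. Denote their flows by $\lambda_1,\lambda_2$ and their potentials by $\phi_1,\phi_2$.

Suppose that $L_i$ has $e_1$ outer and $e_2$ inner vertices. The initial segments of the flow paths through the outer vertices show $e_1\le\lambda_1\le c_1$. The final segments of those through the inner vertices show $e_2\le\lambda_2\le c_2$. Let $\nu$ be the number of positive values among $c_1,c_2$. Since $e_1+e_2=\lambda-c_0$, we get
\[
\phi_1+\phi_2\le3(c-c_0)-(\lambda-c_0)-\nu=\phi+1-2c_0-\nu\le\phi-1.
\]
The last inequality holds because $c_0=0$ implies $e_1,e_2\ge1$ and thus $\nu=2$.

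Every coloring of $L_i$ that occurs in this type is the initial segment of length $\lambda$ of a word with $c_0$ letters ``border'', $c_1$ letters ``outer'', and $c_2$ letters ``inner''. So at most $c!/(c_0!\,c_1!\,c_2!)$ colorings occur. By induction, each accounts for at most $c_1!\,c_2!\,p^{\phi-1}$ patterns.

\medskip
In the remaining two cases, Observation~\ref{obs:chain} shows that the pattern of $U$ lies in $C'=M_b\setminus(M_a\cup L_a)$. We have $N(C')\subseteq L_a\cup L_b\cup Q$, so the colors of $N(C')$ are determined by $a$.

\medskip\noindent\textbf{Case 2: $b=a+1$.}
The type of $U$ is $a$. The members of this type form a cell with $C'$, and this cell has weight $c$. We claim that its flow exceeds $\lambda$. Otherwise it has a cut $M'$ with at most $\lambda$ neighbors in $C'$. There is no edge between $L_a$ and $L_b$, so all neighbors of $M=M_a\cup L_a\cup M'$ in $H$ are among these vertices of $C'$. Thus $M$ is a cut of the original cell with $d_H(M)=\lambda\ge1$ and $M\subsetneq M_{a+1}$. This contradicts the choice of $M_{a+1}$ if $a<m$, and the choice of $m$ if $a=m$. So the new potential is at most $\phi-1$.

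\medskip\noindent\textbf{Case 3: $b>a+1$.}
Then $1\le a<b\le m$ and $[a,b]$ avoids $I_0$. So $[a,b]$ is not busy, which means that $M_b\setminus M_a$ is disconnected. Let $C_1$ be the intersection of one of its components with $C'$, and let $C_2=C'\setminus C_1$. The type of $U$ is $(a,|N(U)\cap C_1|)$. The members of this type form cells with $C_1$ and with $C_2$.

The segment of each flow path from $L_a$ to $L_b$ has its interior in $C_1$ or in $C_2$. Both possibilities occur, since every component of $M_b\setminus M_a$ meets $L_a$. Hence both cells have positive flow, and therefore positive weight, and their flows sum to at least $\lambda$. Their weights $c_1,c_2$ sum to $c$, so their potentials sum to at most $\phi-1$. The type accounts for at most $c_1!\,c_2!\,p^{\phi-1}$ patterns.

\medskip
There are at most $2|I|(k+2)^2\le p$ types, which proves the bound. Every member is passed to at most two cells of smaller total potential. So it occurs in $\OO(k)$ cells of the recursion, and the running time is polynomial.
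\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduce}]
Let $C=V\setminus(W\cup F)$. Grouping the members of $\cG$ by $c=|N(U)\cap C|\le r$ yields at most $r+1$ cells. A member $U$ is the union of the components of $G-(N(U)\cup F)$ that meet $U\cap W$, so it is determined by its pattern. If Lemma~\ref{lem:count} finds no improvement in any of these cells, then $|\cG|\le\sum_{c=0}^r c!\,p^{3c}=(k+2)^{\OO(r)}$.
\end{proof}

\section{Computing a Smaller Covering Family With a Modulator}\label{sec:modulator}

In this section we prove Proposition~\ref{prop:reducemod}, with $\eta$ and $s$ as defined there. To \emph{improve} a candidate now means to compute any candidate that properly contains it. For $Y\subseteq U$, let $\rho_U(Y)$ be the number of neighbors of a $(Y,U)$-minimizer. A sweep is \emph{rooted} if all its sets are rooted.

\subsection{Candidates With Small Neighborhoods}

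We first show that $s$ unused places in a bag suffice to cross any free set.

\begin{lemma}\label{lem:slack}
Let $Y\subseteq R$ be such that $R\setminus Y$ is free, $N(Y)\cap W=N(R)\cap W$, and $d(Y),d(R)\le k+1-s$. Then we can compute a sweep from $Y$ to $R$ in polynomial time.
\end{lemma}
\begin{proof}
We prove the following by induction on $i$. Let $Y\subseteq R$ with $R\setminus Y$ free, and let $X_Y\supseteq N(Y)$ and $X_R\supseteq N(R)$. Assume that the symmetric difference $\Delta=X_Y\triangle X_R$ is free and that
\[
|\Delta|\le12(\eta+1)(4/3)^i\qquad\text{and}\qquad|X_Y|,|X_R|\le k+1-(12+i)(\eta+1).
\]
Then there is a sweep from $Y$ to $R$ with at most $2^i$ steps. The lemma is the case $i=\lceil\log_{4/3}(k+1)\rceil$, where $2^i$ is polynomial in $k$.

For $i=0$ we have $|X_Y\cup X_R|\le k+1$, so $(Y,R)$ is a step. Let $i\ge1$. From the tree decomposition of $G-W$ we obtain a partition of $V\setminus W$ into $D_1,X,D_2$ such that $|X|\le\eta+1$, no edge joins $D_1$ and $D_2$, and $|\Delta\cap D_j|\le2|\Delta|/3$ for $j\in\{1,2\}$; see~\cite[Chapter~7]{Cyg15}. Define
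\[
Y_j=Y\cup(R\cap D_j)\qquad\text{and}\qquad X_j=X\cup(X_R\cap(D_j\cup W))\cup(X_Y\cap D_{3-j}).
\]
A vertex of $N(Y_j)$ in $D_j\cup W$ lies in $N(R)$, and one in $D_{3-j}$ lies in $N(Y)$. So $N(Y_j)\subseteq X_j$. We have $|X_1|+|X_2|\le|X_Y|+|X_R|+2|X|$, so some $j$ satisfies $|X_j|\le k+1-(11+i)(\eta+1)$. Moreover,
\[
X_Y\triangle X_j\subseteq X\cup(\Delta\cap D_j)\qquad\text{and}\qquad X_j\triangle X_R\subseteq X\cup(\Delta\cap D_{3-j}).
\]
Both sets are free and have size at most $9(\eta+1)(4/3)^i=12(\eta+1)(4/3)^{i-1}$. We apply induction to $(Y,Y_j)$ and to $(Y_j,R)$ and concatenate the two sweeps.
\end{proof}

\begin{corollary}\label{cor:small}
Given a family $\cH$ of candidates with at most $k+1-s$ neighbors each, we can compute a family of at most $3^{|W|}4^{k+1}$ candidates that covers $\cH$ in $4^k(|\cH|+n)^{\OO(1)}$ time.
\end{corollary}
\begin{proof}
For $Y\in\cH$, let $Z$ and $T$ be the sets of inner and outer vertices of $W$, and let $A=V\setminus((W\setminus Z)\cup N[T])$. Replace $Y$ by a $(Y,A)$-minimizer $R\in\Imp_G(Z,A,k+1)$. Lemma~\ref{lem:slack} applies to $Y$ and $R$, so $R$ is a candidate by Lemma~\ref{lem:combine}. There are at most $3^{|W|}$ pairs $(Z,T)$.
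\end{proof}

\subsection{Candidates With Large Neighborhoods}

We will apply Proposition~\ref{prop:reduce} with a small value of $r$, and we cannot afford to try all colorings of $W$ each time. The next lemma avoids this. Bounds of this kind are due to Feige and Mahdian~\cite{FM06} and to Anand et al.~\cite{ALLS25}. We include a proof of the form that we need.

\begin{lemma}\label{lem:colorings}
Let $r=k+1-|F|\ge0$. The connected $F$-candidates color $W$ in at most $4^r(|W|+1)^{3r+1}$ ways.
\end{lemma}
\begin{proof}
Let $U$ be a connected $F$-candidate and let $w\in U\cap W$. Let $B=(N(U)\cap W)\setminus F$, let $H=G-(F\cup B)$, and let $T$ be the set of outer vertices of $W$. In $H$, take the largest $(U,V(H)\setminus N_H[T])$-minimizer, and let $R$ be its component that contains $U$. Then $\lambda=d_H(R)\le r$ and $R\cap W=U\cap W$. So $B$ and $R$ determine the coloring.

By Menger's theorem, $H$ has $\lambda$ internally disjoint paths from $R$ to $T$. Put their ends in $T$ into a set $T_0$. For each $v\in N_H(R)$ we add one more vertex to $T_0$. If $v$ has a neighbor in $T$, then we add that neighbor. Otherwise, by the choice of $R$, more than $\lambda$ vertices are needed to separate $R\cup\{v\}$ from $T$. One augmentation then turns our paths into $\lambda+1$ internally disjoint paths from $R\cup\{v\}$ to $T$ with at most one new end in $T$, and we add this end.

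Now $|T_0|\le2r$. Every connected proper superset of $R$ contains some $v\in N_H(R)$. So if it avoids $N_H[T_0]$, then it has more than $\lambda$ neighbors in $H$. By Lemma~\ref{lem:imp}, it follows that $R\in\Imp_H(\{w\},V(H)\setminus N_H[T_0],r)$. Counting the choices of $w$, $B$, $T_0$, and $R$ gives the bound.
\end{proof}

The following lemma limits the number of ways in which a common set can be continued when its bag is almost full.

\begin{lemma}\label{lem:last}
There is a number $q=(k+|W|)^{\OO(s)}$ with the following property. Let $0\le\sigma\le s$, let $Y$ be a non-empty rooted set, and let $\cH$ be a family of at least $(q+1)^\sigma$ candidates. Suppose that every $U\in\cH$ is given with a rooted sweep from $Y$ to $U$ and satisfies $\rho_U(Y)\ge k+2-\sigma$. Then we can improve a member of $\cH$ in $(q+|\cH|+n)^{\OO(1)}$ time.
\end{lemma}
\begin{proof}
We use induction on $\sigma$. The case $\sigma=0$ cannot occur, since $\rho_U(Y)\le d(U)\le k+1$.

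\medskip\noindent\textbf{A common minimizer.}
For $U\in\cH$, let $R_U$ be the largest $(Y,U)$-minimizer without its free components. It contains every rooted $(Y,U)$-minimizer. If $R_{U'}\not\subseteq U$ for some $U,U'\in\cH$, then $U\cup R_{U'}$ improves $U$ by Lemma~\ref{lem:push}. Otherwise all sets $R_U$ have equally many neighbors and contain each other. So they equal one set $R$, which is solved. Lemma~\ref{lem:push} gives a rooted sweep from $R$ to every $U\in\cH$. By the maximality of $R$,
\begin{equation}\label{eq:increase}
\rho_U(R^+)>d(R)\qquad\text{for every rooted set $R^+$ with }R\subsetneq R^+\subseteq U.
\end{equation}
Let $r=k+1-d(R)$, so $0\le r<\sigma$. If $R\in\cH$, then we discard this member.

\medskip\noindent\textbf{The first step.}
For $U\in\cH$, let $Y'$ be the first set of its sweep that differs from $R$. We choose a connected set $B\subseteq Y'\setminus R$ and a vertex $u\in B$ as follows.
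\begin{enumerate}
\item[(a)] If the side $Y'\setminus N[R]$ contains a vertex $u\in W$, then $B$ is the component of the side that contains $u$. This is a connected $N(R)$-candidate.
\item[(b)] Otherwise the side is free. Since $Y'$ is rooted, there is a vertex $u\in N(R)\cap Y'$. Then $B$ consists of $u$ and the components of the side that are adjacent to $u$.
\end{enumerate}
In both cases $N(R\cup B)\subseteq N(R)\cup N(Y')$. So $(R\cup B,Y')$ is a step, whose side consists of the remaining components of the old side. Thus we have a rooted sweep from $R\cup B$ to $U$.

\medskip\noindent\textbf{Few options for the first step.}
Next we choose a set $A\supseteq B$. In case (b), let $A=(V\setminus(W\cup N[R]))\cup\{u\}$. For case (a), collect the sets $B$ of all members in this case and group them by the colors that they give to $W$ as $N(R)$-candidates. Apply Proposition~\ref{prop:reduce} with $F=N(R)$ to each group. By Lemma~\ref{lem:colorings}, this covers all these sets by $(k+|W|)^{\OO(s)}$ $N(R)$-candidates. Choose one that contains $B$, and let $A$ be its component that contains $u$. Then $A$ avoids $N[R]$, so $R\cup A$ is solved.

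In both cases let $H=G-(N[R]\setminus\{u\})$. For every $B'$ with $u\in B'\subseteq A$ we have
\[
N(R\cup B')=(N(R)\setminus\{u\})\cup N_H(B'),
\]
and this union is disjoint. Since $N_H(B)\subseteq N(Y')\setminus N(R)$, we have $d_H(B)\le r$. Choose $B^+\in\Imp_H(\{u\},A,r)$ that is a $(B,A)$-minimizer in $H$. Then $R^+=R\cup B^+$ is a rooted $(R\cup B,R\cup A)$-minimizer in $G$. In case (a) it is solved by Lemma~\ref{lem:restrict}. In case (b) it is solved because $(R,R^+)$ is a narrow pair with a free side. Over all members, there are $(k+|W|)^{\OO(s)}$ choices for $u$, $A$, and $B^+$. We let $q$ be this bound.

\medskip\noindent\textbf{Recursion.}
Apply Lemma~\ref{lem:push} to the sweep from $R\cup B$ to $U$, with $R^+$ as both the solved set and the minimizer. If $R^+\not\subseteq U$, then this improves $U$. Otherwise we obtain a rooted sweep from $R^+$ to $U$, and $\rho_U(R^+)\ge k+2-(\sigma-1)$ by~\eqref{eq:increase}. Suppose that no member is improved. At least $(q+1)^\sigma-1\ge q(q+1)^{\sigma-1}$ members remain, so $(q+1)^{\sigma-1}$ of them share the same set $R^+$. We apply induction to these members.
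\end{proof}

\subsection{Putting the Pieces Together}

\begin{proof}[Proof of Proposition~\ref{prop:reducemod}]
We describe a procedure that either improves a member of $\cG$ or outputs the desired family. After an improvement we replace the member and start again, which happens at most $n|\cG|$ times.

The \emph{descendants} of $U\in\cG$ are $U$, its parts, their parts, and so on. They form a laminar family of at most $2n$ candidates, and each has a rooted sweep to $U$. Call a descendant $Y$ of $U$ \emph{small} if $\rho_U(Y)\le k+1-s$. Trimming $U$ around such a set $Y$ gives a candidate that contains $Y$ and has at most $k+1-s$ neighbors. By Corollary~\ref{cor:small}, we can compute a family $\cB$ of $2^{\OO(k+|W|)}$ candidates that covers all small descendants of all members.

Let $\cG'$ consist of the members that are not small descendants of themselves. For $U\in\cG'$, let $Y$ be an inclusion-minimal descendant that is not small. Its parts are covered by $\cB$, so some $A\in\Extend(\cB)$ contains $Y$ by Lemma~\ref{lem:extend}. Choose a $(Y,A)$-minimizer $R\in\Imp_G(Y\cap W,A,k+1)$, and apply Lemma~\ref{lem:push} to the sweep from $Y$ to $U$. If $R\not\subseteq U$, then this improves $U$. Otherwise we get a rooted sweep from $R$ to $U$, and $\rho_U(R)\ge\rho_U(Y)\ge k+2-s$.

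There are $2^{\OO(k+|W|)}$ possible sets $R$. If $(q+1)^s$ members share the same one, then Lemma~\ref{lem:last} improves one of them. Otherwise $|\cG'|\le2^{\OO(k+|W|)}(q+1)^s$, and we output $\cB\cup\cG'$.
\end{proof}

\section{Correctness and Running Time Analysis}\label{sec:correct}

We first verify the dynamic program and then derive the two theorems.

\begin{proposition}\label{prop:correct}
If $\tw(G)\le k$, then $V\in\cF_n$. If $V\in\cF_n$, then we can compute in polynomial time a set $X\supseteq W$ and a tree decomposition of its torso of width at most $k$.
\end{proposition}
\begin{proof}
The parts of a candidate are smaller candidates. By Lemma~\ref{lem:extend} and induction, $\cF_i$ covers every candidate with at most $i$ vertices. If $\tw(G)\le k$, then $V$ is a candidate by Lemma~\ref{lem:torso}, so $V\in\cF_n$. Every member of $\cF_n$ is stored with a valid ordering, so the second statement also follows from Lemma~\ref{lem:torso}.
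\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $G$ is connected and that $1\le k\le n$. By Theorem~\ref{thm:apx}, we either conclude that $\tw(G)>k$ or obtain a tree decomposition of width at most $2k+1$. Throughout, we keep the number of bags at most $n$ by merging any bag into a neighboring bag that contains it.

While a largest bag $W_0$ has at least $k+2$ vertices, we compute $\cF_n$ for $W=W_0$. If $V\notin\cF_n$, then $\tw(G)>k$ by Proposition~\ref{prop:correct}. Otherwise the same proposition provides the input for Theorem~\ref{thm:kl}, which reduces the number of bags of size $|W_0|$ without creating a larger bag. After $\OO(kn)$ iterations the width is at most $k$.

We implement $\Reduce$ by applying Proposition~\ref{prop:reduce} with $F=\emptyset$ separately to each coloring of $W$. Since $|W|\le2k+2$, every $\cF_i$ has at most $3^{|W|}(k+2)^{\OO(k)}=2^{\OO(k\log k)}$ members. By Lemma~\ref{lem:extend} and Proposition~\ref{prop:reduce}, each of the $n$ rounds takes $2^{\OO(k\log k)}\cdot n^{\OO(1)}$ time.
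\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mod}]
We may assume that $G$ is connected and has an edge. We compute a tree decomposition of $G-S$ of width at most $2\eta+1$ with Theorem~\ref{thm:apx}. Then we run the algorithm above for $k=1,2,\dots$ until it succeeds, which happens for some $k\le|S|+\eta$. We make two changes. We use $W=W_0\cup S$, and we implement $\Reduce$ by Proposition~\ref{prop:reducemod}, using the restriction of our tree decomposition to $G-W$.

Correctness is unaffected, because Proposition~\ref{prop:correct} holds for every $W$ and yields $X\supseteq W\supseteq W_0$. We have $k+|W|=\OO(|S|+\eta)$ and $s=\OO(\eta\log(|S|+\eta+1))$. Hence
\[
\log\Gamma=\OO(|S|+\eta^2\log^3(|S|+\eta+1)),
\]
and the running time is $(\Gamma+n)^{\OO(1)}$. For fixed $\eta$, we first compute a minimum modulator with Theorem~\ref{thm:findmod}.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

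We have lowered the parameter dependence of exact treewidth computation from $2^{\OO(k^2)}$ to $2^{\OO(k\log k)}$. We have also extended single exponential running time from the feedback vertex number to the deletion distance to any fixed treewidth.

The main remaining question is whether the logarithmic factor can be removed. It enters only through Lemma~\ref{lem:count}. A single exponential procedure that covers every family of candidates by $2^{\OO(k+|W|)}\cdot n^{\OO(1)}$ candidates would therefore give a single exponential algorithm for all graphs. It would also be interesting to match Theorem~\ref{thm:main} in polynomial space, or with a linear dependence on $n$. Finally, our results do not address the question from~\cite{MZZ25} about the deletion distance to chordal graphs.

\end{document}
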